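\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\xb}{\mathrm{x}}
\newcommand{\vb}{\mathrm{v}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Propagation of chaos for the Coulomb GLE]{Propagation of chaos for the generalized Langevin equation with Coulomb interaction and no viscosity}
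\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the mean-field limit of $N$ point charges in $\R^3$ governed by the generalized Langevin equation. The Coulomb force is not cut off, the viscosity may be zero, and the memory kernel need not have a Markovian representation. It is enough that the spectral density $S$ of the kernel be locally bounded below and that $|\omega|S(\omega)\to\infty$. Chaos then propagates along trajectories for as long as the limiting force field stays bounded. For the fractional Langevin equation, whose kernel is $t^{-\theta}$, the rate is $N^{-\theta/(4-\theta)+o(1)}$ for every $\theta\in(0,1)$. We also derive the Vlasov--Poisson--Fokker--Planck equation, globally in time, from inviscid particles with exponential memory in a joint white-noise and mean-field limit. The proof removes one particle by a change of measure and bounds its conditional density through the fluctuation-dissipation relation.
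\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $N\ge2$. This paper concerns $N$ particles in $\R^3$ that obey the generalized Langevin equation (GLE) in the mean-field scaling,
\begin{equation}\label{eq:GLE}
\begin{aligned}
\dd x_i(t)&=v_i(t)\,\dd t,\qquad i=1,\dots,N,\\
\dd v_i(t)&=-\gamma v_i(t)\,\dd t-\nabla U(x_i(t))\,\dd t-\frac1N\sum_{j\ne i}\nabla G(x_i(t)-x_j(t))\,\dd t\\
&\qquad-\int_0^tK(t-s)v_i(s)\,\dd s\,\dd t+\dd B_i(t).
\end{aligned}
\end{equation}
Here $U$ is an external potential, $G(x)=a/|x|$ is the repulsive Coulomb potential, $\gamma\ge0$ is the viscosity and $K$ is the memory kernel. The thermal forces $\dot B_i$ are independent, stationary and Gaussian. The fluctuation-dissipation relation fixes their covariance to be $2\gamma\delta_0(t-s)+K(|t-s|)$. The standard model of subdiffusion in a viscoelastic medium is the fractional Langevin equation \cite{KX,Lutz}, in which
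\begin{equation}\label{eq:fractional}
\gamma=0,\qquad K(t)=c\,t^{-\theta},\qquad 0<\theta<1.
\end{equation}

Duong and Nguyen \cite{DN} studied GLEs with singular interactions for fixed $N$, when $K$ is a finite sum of exponentials. They proved geometric ergodicity for $\gamma\ge0$ and a small mass limit for $\gamma>0$. To describe a macroscopic system one must also let $N\to\infty$. The particles are then expected to become independent copies of the solution of
\begin{equation}\label{eq:limit}
\begin{aligned}
\dd\bar x(t)&=\bar v(t)\,\dd t,\qquad \rho_t=\mathrm{Law}(\bar x(t)),\\
\dd\bar v(t)&=-\gamma\bar v(t)\,\dd t-(\nabla U+\nabla G*\rho_t)(\bar x(t))\,\dd t-\int_0^tK(t-s)\bar v(s)\,\dd s\,\dd t+\dd B(t).
\end{aligned}
\end{equation}
For regular interactions and finitely many memory variables, this equation was studied by Duong and Pavliotis \cite{DP}, who asked for a proof of propagation of chaos without the Markovian structure. We give such a proof for the exact Coulomb force in three dimensions, and we do not need viscosity for it.

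\subsection{Propagation of chaos}\label{sec:intro:chaos}
Suppose that the spectral density $S$ of the thermal force is bounded below on compact sets and satisfies
\begin{equation}\label{eq:spectral}
|\omega|\,S(\omega)\to\infty\qquad\text{as }|\omega|\to\infty.
\end{equation}
We show that the particles \eqref{eq:GLE} follow independent copies of \eqref{eq:limit} on every time interval on which $\nabla G*\rho_t$ is bounded. No smoothness is required of the initial law, and no smallness of the charge. Condition \eqref{eq:spectral} holds for all the kernels \eqref{eq:fractional}, and for these the error is at most $N^{-\theta/(4-\theta)+o(1)}$. The precise statements are Theorem \ref{thm:main} and Corollary \ref{cor:fixed}.

For Lipschitz forces, propagation of chaos is classical \cite{Sz}; see \cite{LM} for recent work on systems with memory. The results on second order systems with singular forces concern the case $K=0$, and they fall into three groups. The first treats the Coulomb force with an $N$-dependent cut-off \cite{CCS,FP,HLP,LP}. The second needs neither cut-off nor noise \cite{BDJ,HJ}. It has recently reached the planar Coulomb force \cite{DJ} and the sub-Coulomb forces in $\R^3$ \cite{NN}, but not the Coulomb force in $\R^3$. The third group does reach this force, with the help of white noise. Bresch, Jabin and Soler \cite{BJS} obtained a short-time result for restricted initial data, and the three-dimensional result was completed by Feng and Wang \cite{FW}; see also \cite{JW}. These are results on Fokker--Planck equations, and in \cite{BJS} the Laplacian in velocity is what recovers the derivative lost in the BBGKY hierarchy. In the case \eqref{eq:fractional} there is no such Laplacian, and the law of $(x_i,v_i)_{i\le N}$ solves no closed equation. To our knowledge, ours is the first mean-field limit for the uncut three-dimensional Coulomb force, with general velocity distributions, in which no white noise is present.

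The difficulty is to show that a given particle seldom passes very close to the others, although it has influenced all of them. We use two ingredients. First, we hide the force exerted by this particle in the noise of the others. This is a partial Girsanov transformation, an idea of Jabir, Talay and Toma\v sevi\'c \cite{JTT}; for singular systems with fractional noise see \cite{GLM}. The Coulomb force is far too singular for Novikov's condition. However, the force of one particle carries the factor $1/N$, and we only transform until its first very close encounter. Under the new measure it is a test particle in an independent, very rough field. Second, we bound the density of such a test particle with no reference to the regularity of the field. Without memory this would follow from Liouville's theorem. With memory we deduce it from the Hamiltonian heat bath of \cite{FKM,Zw}, by the computation behind the work identities of \cite{BK,Ja}. The final Gronwall argument weights positions and velocities differently, as in \cite{LP}.

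\subsection{White-noise limit}\label{sec:intro:white}
Our estimate is non-asymptotic, so the kernel may depend on $N$. Take $\gamma=0$ and $K(t)=\bar\gamma\alpha e^{-\alpha t}$. Then \eqref{eq:GLE} is the inviscid Markovian system of \cite{DN} with one auxiliary variable per particle. Its white-noise limit $\alpha\to\infty$ is known for smooth potentials \cite{OP}, and the singular case is raised in the closing remark of \cite{DN}. We treat this limit jointly with $N\to\infty$. If $\alpha\gg N^{1/4}$, the particles converge to the Vlasov--Poisson--Fokker--Planck dynamics, and for $U=0$ they do so on every bounded time interval. See Corollary \ref{cor:white}.

We do not cover $\gamma=0$ with a fixed bounded kernel, such as a fixed finite sum of exponentials. Bounded kernels have integrable $S$, which is incompatible with \eqref{eq:spectral}. We return to this in Remark \ref{rem:open}.

\subsection{Organization of the paper}
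Section \ref{sec:results} contains the assumptions and the statements. In Section \ref{sec:apriori} we prove the density bound for a single particle and deduce the well-posedness of \eqref{eq:GLE} and \eqref{eq:limit}. The mean-field limit is proved in Section \ref{sec:limit}. Appendix \ref{sec:appendix} collects elementary estimates on singular sums.

\section{Assumptions and main results}\label{sec:results}

We write $x_{ij}=x_i-x_j$ and $v_{ij}=v_i-v_j$, and we denote by $\|\cdot\|_T$ the supremum norm on $[0,T]$.

\subsection{Main assumptions}
The next three assumptions are in force throughout.

\begin{assumption}\label{as:U}
$U\in C^2(\R^3;[0,\infty))$ has a bounded Hessian.
\end{assumption}

\begin{assumption}\label{as:G}
$G\in C^2(\R^3\setminus\{0\};[0,\infty))$ is even, and for some $a>0$,
\[
|\nabla^kG(x)|\le a|x|^{-1-k},\qquad k=0,1,2.
\]
\end{assumption}

\begin{assumption}\label{as:f}
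The initial states $(x_i(0),v_i(0))$ are independent of each other and of the noises. They have a common density $f_0$ such that, for some $A>0$,
\[
f_0(x,v)\le Ae^{-U(x)-|v|^2/2},\qquad \int|x|^2f_0\,\dd x\,\dd v<\infty.
\]
\end{assumption}

\begin{remark}
The choice $U=0$ is allowed. Assumption \ref{as:G} covers the Coulomb and Yukawa potentials of any strength. Assumption \ref{as:f} holds for every bounded density with compact support.
\end{remark}

\begin{definition}\label{def:bath}
A \emph{bath} is a pair $(\gamma,K)$, with $\gamma\ge0$ and $K\in L^1_{\rm loc}([0,\infty))$, such that the distribution $2\gamma\delta_0+K(|\cdot|)$ is positive definite. It \emph{contains the mode} $(\lambda,\alpha)$, where $\lambda>0$ and $\alpha\ge1$, if $(\gamma,K-\lambda^2e^{-\alpha\,\cdot})$ is again a bath.
\end{definition}

If $2\gamma\delta_0(t)+K(|t|)=\int e^{\mathrm i\omega t}S(\omega)\,\dd\omega$ in the sense of distributions, we call $S$ the spectral density. The bath then contains the mode $(\lambda,\alpha)$ exactly when
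\begin{equation}\label{eq:mode}
S(\omega)\ge\frac{\lambda^2\alpha}{\pi(\alpha^2+\omega^2)}\qquad\text{for a.e. }\omega.
\end{equation}

Given a bath, set $\Lambda(t)=\gamma+\int_0^tK(s)\,\dd s$. Its noise $B$ is the continuous centered Gaussian process with $B(0)=0$, stationary increments, and independent coordinates of variance $2\int_0^t\Lambda(s)\,\dd s$ at time $t$. A GLE with total force $F$ is understood in the integrated form
\begin{equation}\label{eq:integrated}
\dot x=v,\qquad v(t)=v(0)+\int_0^tF(s)\,\dd s-\int_0^t\Lambda(t-s)v(s)\,\dd s+B(t).
\end{equation}
For locally Lipschitz forces this has a unique local solution for every path of $B$.

\begin{proposition}\label{prop:wp}
For every bath and every $n\le N$, the system \eqref{eq:GLE} with $n$ particles and coupling constant $1/N$ has almost surely a unique global solution without collisions. Moreover $\E|v_i(t)|^2\le C$ for $t\le T$, where $C$ depends only on $T$, an upper bound for $\|\Lambda\|_T$, and the data $U,a,f_0$.
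\end{proposition}

\begin{proposition}\label{prop:limit}
For every bath there is $T^*\in(0,\infty]$ such that \eqref{eq:limit}, with initial law $f_0$, has a unique solution on $[0,T^*)$ satisfying $\sup_{t\le T}\|\rho_t\|_\infty<\infty$ for all $T<T^*$. If $T^*<\infty$, then $\sup_{t<T^*}\|\nabla G*\rho_t\|_\infty=\infty$. Also, $T^*\to\infty$ as $a\to0$.
\end{proposition}

\subsection{Propagation of chaos}
We allow the limiting equation to have its own bath $(\bar\gamma,\bar K)$, with integrated kernel $\bar\Lambda$, noise $\bar B$ and existence time $T^*$. Let $(B_i,\bar B_i)$ be i.i.d.\ couplings of the two noises, independent of the initial data. Let $(\bar x_i,\bar v_i)$ solve \eqref{eq:limit} for the bath $(\bar\gamma,\bar K)$, with noise $\bar B_i$ and initial state $(x_i(0),v_i(0))$. These processes are i.i.d. We measure the error by
\[
\Delta_N(T)=\E\Big[1\wedge\big(\|x_1-\bar x_1\|_T+\|v_1-\bar v_1\|_T\big)\Big].
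\]
By exchangeability, $\Delta_N(T)\to0$ implies that the paths of any fixed number of particles converge in law to independent copies of the limit.

\begin{theorem}\label{thm:main}
Let $T<T^*$, and suppose that $(\gamma,K)$ contains the mode $(\lambda,\alpha)$. Let $R\in(0,1]$ and $\eps\in(0,e^{-2}]$ satisfy
\begin{equation}\label{eq:eps}
NR^2+\frac1{\lambda^2N}\Big(\frac\alpha R+\frac1{\alpha R^3}\Big)+N^{-1/3}+\|\Lambda-\bar\Lambda\|_{L^1(0,T)}+\E\|B_1-\bar B_1\|_T\le\eps.
\end{equation}
Then
\begin{equation}\label{eq:main}
\Delta_N(T)\le C\eps\exp\big(C\sqrt{\log(1/\eps)}\big).
\end{equation}
The constant $C$ depends only on $T,U,a,f_0$ and on upper bounds
\[
\Gamma\ge\|\Lambda\|_T+\|\bar\Lambda\|_T,\qquad \rho_*\ge1\vee\sup_{t\le T}\|\rho_t\|_\infty.
\]
\end{theorem}

When the two baths agree we take $\bar B_i=B_i$, and the last two terms on the left of \eqref{eq:eps} vanish.

\begin{corollary}\label{cor:fixed}
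Let \eqref{eq:GLE} and \eqref{eq:limit} have the same bath, independent of $N$, and let $T<T^*$.

\textup{(a)} If the spectral density is bounded away from zero on compact sets and satisfies \eqref{eq:spectral}, then $\Delta_N(T)\to0$.

\textup{(b)} If $K(t)=ct^{-\theta}+K_1(t)$, where $c>0$, $0<\theta<1$ and $(\gamma,K_1)$ is any bath, possibly $(0,0)$, then
\[
\Delta_N(T)\le CN^{-\theta/(4-\theta)}e^{C\sqrt{\log N}}.
\]

\textup{(c)} If $\gamma>0$ and $(0,K)$ is any bath, then the bound in \textup{(b)} holds with $\theta=1$.
\end{corollary}

\subsection{White-noise limit}
For the bath $(\bar\gamma,0)$ with $\bar\gamma>0$ and the Coulomb potential, the law of \eqref{eq:limit} solves the Vlasov--Poisson--Fokker--Planck equation
\[
\partial_tf+v\cdot\nabla_xf-(\nabla U+\nabla G*\rho)\cdot\nabla_vf=\bar\gamma\,\nabla_v\cdot(vf+\nabla_vf).
\]
Suppose that $U=0$. Bouchut \cite{Bo} proved that if $f_0\in L^1\cap L^\infty$ has a finite velocity moment of some order above six, this equation has a unique global solution whose force field is bounded on bounded time intervals. By Proposition \ref{prop:limit}, $T^*=\infty$ in this case.

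\begin{corollary}\label{cor:white}
Let $\gamma=0$ and $K(t)=\bar\gamma\alpha e^{-\alpha t}$, where $\alpha=\alpha_N$ and $\alpha N^{-1/4}\to\infty$. Let the limiting bath be $(\bar\gamma,0)$, and let $T<T^*$. For a suitable coupling of the noises and all large $N$, \eqref{eq:main} holds with
\[
\eps=C\Big(N^{-1/3}+(N/\alpha^4)^{1/5}+(\alpha^{-1}\log\alpha)^{1/2}\Big)\to0.
\]
\end{corollary}

\section{A priori estimates}\label{sec:apriori}

From now on, $C$ may change from line to line and has only the dependences allowed in the statement being proved. Further dependences are shown in parentheses.

\subsection{Single-particle GLE}
Suppose that $\|\Lambda\|_T\le\Gamma$. Each coordinate of $B(t)-B(s)$ has variance at most $2\Gamma|t-s|$ for $s,t\in[0,T]$. The Sudakov--Fernique comparison with Brownian motion and Gaussian concentration give
\begin{equation}\label{eq:gauss}
\E e^{b\|B\|_T}\le C(b,\Gamma,T),\qquad b>0.
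\end{equation}
If $(x,v)$ solves \eqref{eq:integrated} with $F(s)=-\nabla U(x(s))+g(s)$, Gronwall's inequality gives
\begin{equation}\label{eq:velocity}
\sup_{s\le t}|v(s)|\le C\Big(|v(0)|+|\nabla U(x(0))|+\int_0^t|g(s)|\,\dd s+\|B\|_T\Big),\qquad t\le T.
\end{equation}

In the next lemma, $\E_y$ denotes expectation for the solution started at $y=(x,v)$. The point of part (b) is that the constant does not depend on the field.

\begin{lemma}\label{lem:density}
Let $\|\Lambda\|_T\le\Gamma$, let $t\le T$, and let $\psi\ge0$ be measurable.

\textup{(a)} Let $V\in C^2(\R^d;[0,\infty))$ have a bounded Hessian. The solution of \eqref{eq:integrated} in $\R^d$ with force $-\nabla V$ satisfies
\[
\int\E_y\big[\psi(x(t),v(t))\big]e^{-V(x)-|v|^2/2}\,\dd y\le\int\psi\,e^{-V(x)-|v|^2/2}\,\dd y.
\]

\textup{(b)} Let $\Phi:[0,T]\times\R^3\to\R^3$ be deterministic, bounded, continuous, and Lipschitz in $x$ uniformly in time. For $M>0$, the solution with force $-\nabla U+\Phi$ and initial law $f_0$ satisfies
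\[
\E\Big[\psi(x(t),v(t))\,\one\Big\{\int_0^t|\Phi(s,x(s))|\,\dd s<M\Big\}\Big]\le C\int\psi\,e^{-|v|^2/4}\,\dd y,
\]
where $C$ depends only on $M,T,\Gamma,U$ and $A$.
\end{lemma}

\begin{proof}
\emph{Step 1: finitely many oscillators.} Let $\gamma=0$ and $K(s)=\sum_kc_k^2\cos(\omega_ks)$, a finite sum. Put $\Phi=0$ in case (a) and $V=U$ in case (b). Consider the ordinary differential equation
\begin{equation}\label{eq:KZ}
\dot x=v,\quad \dot v=-\nabla V(x)+\Phi(s,x)+\sum_kc_kz_k,\quad \dot z_k=\omega_kw_k-c_kv,\quad \dot w_k=-\omega_kz_k.
\end{equation}
The last two equations give
\[
z_k(s)=z_k(0)\cos\omega_ks+w_k(0)\sin\omega_ks-c_k\int_0^s\cos\big(\omega_k(s-s')\big)v(s')\,\dd s'.
\]
Hence $(x,v)$ solves the GLE when the $z_k(0),w_k(0)$ are independent standard Gaussian vectors. The flow of \eqref{eq:KZ} preserves Lebesgue measure. The energy $H=V(x)+\frac12|v|^2+\frac12\sum_k(|z_k|^2+|w_k|^2)$ satisfies
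\[
e^{-H(0)}=e^{-H(t)}\exp\Big(\int_0^t\Phi(s,x(s))\cdot v(s)\,\dd s\Big).
\]
We change variables from the initial state to the final state. For $\Phi=0$ this gives (a), with equality.

For (b), note that $s\mapsto(x,-v,z_k,-w_k)(t-s)$ solves \eqref{eq:KZ} with the field $\Phi(t-s,\cdot)$. So the reversed path solves a GLE whose noise $B^*$ is built from $(z_k(t),-w_k(t))_k$. Under the weight $e^{-H(t)}$, this noise has the law of $B$ for every value $(x,v)$ of the final state of the particle. On the event in (b), estimate \eqref{eq:velocity} for the reversed path yields
\[
\int_0^t\Phi(s,x(s))\cdot v(s)\,\dd s\le CM\big(|v|+|\nabla U(x)|+M+\|B^*\|_T\big).
\]
By Assumption \ref{as:f} and \eqref{eq:gauss}, the left side of (b) is at most
\[
C\int\psi(x,v)\exp\Big(-U(x)-\tfrac12|v|^2+CM\big(|v|+|\nabla U(x)|\big)\Big)\dd y.
\]
Since $U\ge0$ has a bounded Hessian, $|\nabla U|^2\le2\|\nabla^2U\|_\infty U$. This proves (b).

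\emph{Step 2: general baths.} Convolve $2\gamma\delta_0+K(|\cdot|)$ with an even smooth probability density that has small support and nonnegative Fourier transform. The result is a smooth positive definite function. Its integral from $0$ is the corresponding mollification of $\operatorname{sign}(s)\Lambda(|s|)$. By Bochner's theorem, this function is a locally uniform limit of finite cosine sums with positive coefficients. There are therefore baths as in Step 1 with
\[
\|\Lambda_n\|_T\le\Gamma+1,\qquad\Lambda_n\to\Lambda\quad\text{in }L^1(0,T).
\]
The covariances of their noises converge, and the variances of the increments are at most $2(\Gamma+1)|s-s'|$. So the noises converge in law in $C([0,T])$. By Skorokhod's representation and Gronwall's inequality, so do the solutions, for each initial state. If $\psi$ is continuous, the functionals in (a) and (b) are lower semicontinuous on path space, and Fatou's lemma gives both inequalities. They are inequalities between measures, so they extend to measurable $\psi$.
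\end{proof}

\subsection{$N$-particle GLEs}
Fix a smooth even function $\chi$ with values in $[0,1]$, which vanishes near the origin and equals $1$ on $\{|x|\ge1\}$. For $r\in(0,1]$ set $G_r(x)=\chi(x/r)G(x)$. Then $0\le G_r\le G$, and
\begin{equation}\label{eq:Gr}
\|\nabla G_r\|_\infty\le Cr^{-2},\qquad\|\nabla^2G_r\|_\infty\le Cr^{-3},\qquad\|\nabla G_r-\nabla G\|_{L^1}\le Cr.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:wp}]
Replace $G$ by $G_r$, and call the global solution $(\xb^r,\vb^r)$. Let $I=N^{-1}\sum_{i<j}G(x_{ij}(0))$. Since $\rho_0$ is bounded, $\E I\le Cn$. Apply Lemma \ref{lem:density}(a) in $\R^{3n}$ with $V=\sum_iU(x_i)+N^{-1}\sum_{i<j}G_r(x_{ij})$. This gives
\begin{equation}\label{eq:domination}
\E\big[e^{-I}\psi(\xb^r(t),\vb^r(t))\big]\le A^n\int\psi\,e^{-|\vb|^2/2}\,\dd\xb\,\dd\vb.
\end{equation}
Take $\psi=\exp\sum_i(\frac14|v_i|^2-|x_i|)$. By Jensen's inequality and exchangeability,
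\[
\tfrac14\E|v_1^r(t)|^2\le C+\E|x_1^r(t)|\le C+\int_0^t\E|v_1^r(s)|^2\,\dd s.
\]
These moments are finite by \eqref{eq:velocity}. Hence $\E|v_1^r(t)|^2\le C$, uniformly in $r$.

It follows that the event $\Omega_L=\{I\le L,\ \|\xb^r\|_T\le L\}$ has probability at least $1-C(N)/L$. If $|x^r_{ij}(t)|\le r$ for some $t\le T$, then
\begin{equation}\label{eq:crossing}
|x_{ij}(0)|\le2r\qquad\text{or}\qquad\int_0^t|v^r_{ij}|\,\one\{|x^r_{ij}|\le2r\}\,\dd s\ge r.
\end{equation}
By \eqref{eq:domination}, this integral taken up to $T$ has expectation at most $C(N,L)r^3$ on $\Omega_L$. So the probability that some pair comes within distance $r$ is at most $C(N)/L+C(N,L)r^2$. Outside this event $(\xb^r,\vb^r)$ solves the original system on $[0,T]$. Letting $r\to0$ and then $L\to\infty$ gives existence, and the moment bound follows from Fatou's lemma. Uniqueness holds because the force is locally Lipschitz away from collisions.
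\end{proof}

\subsection{The limiting equation}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Let $\Pi_b$ be the projection of $\R^3$ onto the closed ball of radius $b$. Replace the field $\nabla G*\rho_t$ in \eqref{eq:limit} by $\Pi_b(\nabla G_r*\rho_t)$. The usual contraction argument gives a global solution $(x^r,v^r)$. By Lemma \ref{lem:density}(b) with $M=bT+1$, its spatial density $\rho^r_t$ is bounded on $[0,T]$ by a constant $C(b,T)$ that does not depend on $r$ or $a$.

Compare two such solutions with the same noise and initial state, and let $\delta=1\wedge|x^r(t)-x^{r'}(t)|$. Write the convolutions as expectations over an independent copy of the pair. Then \eqref{eq:Gr}, Lemma \ref{lem:pointwise} and the density bound give
\[
\E\big|\nabla G_r*\rho_t^r(x^r(t))-\nabla G_{r'}*\rho_t^{r'}(x^{r'}(t))\big|\le C(b,T)\big(r+r'+\E\,\varpi(\delta)\big),
\]
where $\varpi(\delta)=\delta\log(e/\delta)$ is concave and increasing on $[0,1]$. By Osgood's lemma, $(x^r,v^r)$ is Cauchy in $L^1(\P;C([0,T]))$ as $r\to0$. The same estimate gives uniqueness among solutions with bounded density.

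If random points $X,X'$ have densities $\rho,\rho'$ bounded by $C(b,T)$, then \eqref{eq:Gr} gives
\[
\|\nabla G*(\rho-\rho')\|_\infty\le C(b,T)\inf_{0<s\le1}\big(s+s^{-3}\E|X-X'|\big).
\]
So the fields converge uniformly, the limit solves the equation with field $\Pi_b(\nabla G*\rho_t)$, and $t\mapsto\|\nabla G*\rho_t\|_\infty$ is continuous. The limit solves \eqref{eq:limit} up to the first time $T_b$ at which this norm is at least $b$. For $b>\|\nabla G*\rho_0\|_\infty$ we have $T_b>0$, and $T_b$ is strictly increasing in $b$ while finite. Thus $T^*=\sup_bT_b$ has the first two properties. Finally, for $b=1$ we have $\|\nabla G*\rho_t\|_\infty\le aC(T)$ on $[0,T]$, so $T^*\ge T$ when $a$ is small.
\end{proof}

\section{Mean-field limit}\label{sec:limit}

\subsection{Heuristic argument}\label{sec:heuristic}
This subsection explains \eqref{eq:eps} and is not used in the proofs. If particle $1$ were independent of the others, it would come within distance $R$ of one of them with probability of order $NR^2$. Until then, the forces $h_j$ that it exerts would satisfy
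\[
\sum_j\E|h_j|^2\approx\frac1{NR},\qquad\sum_j\E|\dot h_j|^2\approx\frac1{NR^3}.
\]
Absorbing $h_j$ into a mode $(\lambda,\alpha)$ of the noise of particle $j$ costs an entropy of order $\lambda^{-2}\int(\alpha|h_j|^2+\alpha^{-1}|\dot h_j|^2)\,\dd t$. This accounts for the first two terms of \eqref{eq:eps}. With $\alpha=1/R$, both are small when $R$ is a little below $N^{-1/2}$ and $\lambda^2\approx\alpha S(\alpha)$ is large, which is \eqref{eq:spectral}.

The argument is not circular, because we stop when the cost reaches a threshold and estimate the probability of stopping under the new measure. There the independence is exact. We must also stop when the impulse received by particle $1$ is too large for Lemma \ref{lem:density}(b). This requires the other particles to be crowded, which is controlled by their distance from the mean-field copies.

\subsection{Removing one particle}\label{sec:removal}
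We adopt the hypotheses of Theorem \ref{thm:main} and set
\[
q=\log(1/\eps)\ge2,\qquad\D=\{2^{-k}:k\ge0\},\qquad\kappa=\tfrac{4\pi}3,\qquad C_0=32\kappa\rho_*.
\]
For a configuration $\xb'$ of $N-1$ points, let $n_\ell(x;\xb')$ be the number of its points within distance $\ell$ of $x$, divided by $N$. We measure crowding by
\begin{equation}\label{eq:Z}
Z(x;\xb')=\sum_{\ell\in\D}\ell^{-2}n_\ell(x;\xb')\,\one\{n_\ell(x;\xb')>C_0\ell^3\},\qquad\Z(\xb')=\int_{\R^3}Z(x;\xb')\,\dd x.
\end{equation}
Since $\int n_\ell\,\dd x\le\kappa\ell^3$, we have $\Z\le2\kappa$. Write
\[
Z_i=Z\big(x_i;(x_j)_{j\ne i}\big),\qquad J_i=\frac1N\sum_{j\ne i}|x_{ij}|^{-2}.
\]
A decomposition into dyadic shells shows that
\begin{equation}\label{eq:JZ}
Z_i\le2J_i,\qquad J_i\le1+8C_0+4Z_i.
\end{equation}

For $j\ne i$, define
\[
h_{ji}=-\frac1N\nabla G(x_{ji}),\qquad u_{ji}=\frac{\dot h_{ji}+\alpha h_{ji}}{\lambda\sqrt{2\alpha}},\qquad
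\mathcal C_i(t)=\sum_{j\ne i}\Big(\frac{|h_{ji}(0)|^2}{\lambda^2}+\int_0^t|u_{ji}|^2\,\dd s\Big).
\]
Let $M=(1+8C_0)T+4$. Let $\sigma_i$ be the first time $t\in[0,T]$ at which
\begin{equation}\label{eq:sigma}
\min_{j\ne i}|x_{ij}(t)|\le R,\qquad\text{or}\qquad\mathcal C_i(t)\ge\frac1q,\qquad\text{or}\qquad\int_0^tJ_i\,\dd s\ge M,
\end{equation}
with $\sigma_i=\infty$ if there is no such time. Note that $\sigma_i$ places no restriction on encounters among the other particles. From now on $\xb'=(x_2,\dots,x_N)$.

\begin{proposition}\label{prop:key}
For $t\le T$,
\[
\P(\sigma_1\le t)+\E\int_0^{t\wedge\sigma_1}Z_1\,\dd s\le Cq\eps+C\int_0^t\Big(\E\,\Z(\xb'(s))+\P(\sigma_1\le s)\Big)\dd s.
\]
\end{proposition}

\begin{proof}
Write $\sigma=\sigma_1$. The statement involves only the law of \eqref{eq:GLE}. Since the bath contains the mode $(\lambda,\alpha)$, we may assume that for $j\ge2$,
\[
B_j(t)=B_j'(t)+\lambda\int_0^tz_j\,\dd s,\qquad\dd z_j=-\alpha z_j\,\dd t+\sqrt{2\alpha}\,\dd W_j.
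\]
Here $B_j'$ is the noise of the remaining bath, $z_j(0)$ is standard Gaussian, $W_j$ is a Brownian motion, and all of these are independent. Let $\mathcal G$ be generated by the initial states of all particles and the entire paths of $B_1$ and the $B'_j$. Let $\mathcal F_t$ be the completed filtration generated by $\mathcal G$, the $z_j(0)$, and the $W_j$ up to time $t$. The solution is adapted, and $\{\sigma>0\}\in\mathcal G$.

\emph{Step 1: change of measure.} Set $\zeta_j=\lambda^{-1}h_{j1}(0)\one\{\sigma>0\}$, which is $\mathcal G$-measurable, and $u_j(t)=u_{j1}(t)\one\{t<\sigma\}$. By \eqref{eq:sigma},
\[
\Sigma:=\sum_{j\ge2}\Big(|\zeta_j|^2+\int_0^T|u_j|^2\,\dd s\Big)\le\frac1q.
\]
Let $Y=\sum_{j\ge2}(\zeta_j\cdot z_j(0)+\int_0^Tu_j\cdot\dd W_j)$. Then $\E e^{-pY-p^2\Sigma/2}=1$ for every real $p$. Define $\dd\Q=e^{-Y-\Sigma/2}\,\dd\P$. For $p=q$ and $p=1-q$,
\[
\E\big[(\dd\Q/\dd\P)^p\big]\le e^{p(p-1)/(2q)}\le e^{q/2}.
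\]
If $0\le X\le1$, H\"older's inequality gives $\E X\le e^{1/2}(\E_\Q X)^{1-1/q}$, and the same with $\P$ and $\Q$ exchanged. Since $\eps^{-1/q}=e$, we obtain
\begin{equation}\label{eq:transfer}
\E X\le e^{3/2}(\E_\Q X+\eps),\qquad\E_\Q X\le e^{3/2}(\E X+\eps).
\end{equation}

Let $\tilde z_j$ solve the equation for $z_j$, with initial value $z_j(0)+\zeta_j$ and with $W_j+\int_0^\cdot u_j\,\dd s$ in place of $W_j$. Set $\tilde B_j=B_j'+\lambda\int_0^\cdot\tilde z_j\,\dd s$. By the Gaussian shift formula and Girsanov's theorem, under $\Q$ the $\tilde z_j$ are independent stationary Ornstein--Uhlenbeck processes, independent of $\mathcal G$. Also $\Q=\P$ on $\mathcal G$. Hence the initial states together with $B_1,\tilde B_2,\dots,\tilde B_N$ have under $\Q$ the joint law that the initial states and $B_1,\dots,B_N$ have under $\P$.

\emph{Step 2: particle $1$ is a test particle under $\Q$.} Let $(\tilde\xb',\tilde\vb')$ solve the system of the particles $2,\dots,N$ alone, with the same initial states and the noises $\tilde B_j$. By Proposition \ref{prop:wp} it exists on $[0,T]$, and
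\begin{equation}\label{eq:energy}
\E_\Q|\tilde v_j(t)|^2\le C.
\end{equation}
Under $\Q$ it is independent of $(x_1(0),v_1(0),B_1)$. Let $(\tilde x_1,\tilde v_1)$ solve \eqref{eq:integrated} with these data and the force $-\nabla U+\Phi$, where
\[
\Phi(t,x)=-\frac1N\sum_{j\ge2}\nabla G_R(x-\tilde x_j(t)).
\]
For $t<\sigma$, the definition of $u_j$ gives $\tilde z_j=z_j+h_{j1}/\lambda$, so $\tilde B_j(t)=B_j(t)+\int_0^th_{j1}\,\dd s$. By pathwise uniqueness, $(\tilde x_j,\tilde v_j)=(x_j,v_j)$ for $j\ge2$ and $t<\sigma$. The same then holds for $j=1$, since $|x_{1j}|>R$ before $\sigma$. Moreover $\int_0^t|\Phi(s,\tilde x_1(s))|\,\dd s<aM$ for $t<\sigma$.

We now condition on $(\tilde\xb',\tilde\vb')$ and apply Lemma \ref{lem:density}(b). For every measurable $\Psi\ge0$,
\begin{equation}\label{eq:conditional}
\E_\Q\big[\one\{t<\sigma\}\Psi(x_1,v_1,\xb',\vb')(t)\big]\le C\,\E_\Q\int\Psi\big(x,v,\tilde\xb'(t),\tilde\vb'(t)\big)e^{-|v|^2/4}\,\dd x\,\dd v.
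\end{equation}

\emph{Step 3: the three ways of stopping.} Let $\Omega_0=\{\min_{j\ge2}|x_{1j}(0)|>2R\}$. Since $\rho_0$ is bounded, $\Q(\Omega_0^c)\le CNR^3\le C\eps$. As in \eqref{eq:crossing}, the $\Q$-probability that $\Omega_0$ occurs and that we stop by the first condition in \eqref{eq:sigma} is at most
\[
\frac1R\,\E_\Q\int_0^{T\wedge\sigma}\sum_{j\ge2}|v_{1j}|\,\one\{|x_{1j}|\le2R\}\,\dd s\le CNR^2\le C\eps.
\]
Here we used \eqref{eq:conditional} and \eqref{eq:energy}.

For the second condition, Assumption \ref{as:G} gives
\[
|u_j|^2\le\frac C{\lambda^2N^2}\Big(\frac\alpha{|x_{1j}|^4}+\frac{|v_{1j}|^2}{\alpha|x_{1j}|^6}\Big)\one\{|x_{1j}|>R\}\,\one\{t<\sigma\}.
\]
Also $\E_\Q[\one_{\Omega_0}\mathcal C_1(0)]\le C/(\lambda^2NR)$, and $\alpha\ge1$. By \eqref{eq:conditional} and \eqref{eq:energy},
\[
\E_\Q\big[\one_{\Omega_0}\mathcal C_1(T\wedge\sigma)\big]\le\frac C{\lambda^2N}\Big(\frac\alpha R+\frac1{\alpha R^3}\Big)\le C\eps.
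\]
So stopping by the second condition has $\Q$-probability at most $Cq\eps$.

If we stop by the third condition at a time $\sigma\le t$, then $\int_0^{t\wedge\sigma}Z_1\,\dd s\ge1$, by \eqref{eq:JZ} and the choice of $M$. Altogether,
\[
\Q(\sigma\le t)\le Cq\eps+\E_\Q\int_0^{t\wedge\sigma}Z_1\,\dd s.
\]
Finally, we use \eqref{eq:conditional}, the identity $\tilde\xb'(s)=\xb'(s)$ for $s<\sigma$, and the bound $\Z\le2\kappa$ to get
\[
\E_\Q\int_0^{t\wedge\sigma}Z_1\,\dd s\le C\int_0^t\E_\Q\Z(\tilde\xb'(s))\,\dd s\le C\int_0^t\Big(\E_\Q\Z(\xb'(s))+\Q(\sigma\le s)\Big)\dd s.
\]
This proves the proposition with $\Q$ in place of $\P$. All the random variables in its statement are bounded by constants, since $\int_0^{t\wedge\sigma}Z_1\,\dd s\le2M$ by \eqref{eq:JZ}. Applying \eqref{eq:transfer} to both sides completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Set
\begin{align*}
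D(t)&=\P(\sigma_1\le t)+\E\sup_{s\le t\wedge\sigma_1}|x_1(s)-\bar x_1(s)|,\\
V(t)&=\E\sup_{s\le t\wedge\sigma_1}|v_1(s)-\bar v_1(s)|.
\end{align*}
Since $\|\nabla G*\rho_t\|_\infty\le C$, estimate \eqref{eq:velocity} shows that $\E\|\bar v_1\|_T\le C$ and that $D$ and $V$ are bounded. Let $\delta_i(t)=1\wedge|x_i(t)-\bar x_i(t)|$. By exchangeability, $\E\delta_i(t)\le D(t)$.

Lemma \ref{lem:iid}(b) gives $\E\,\Z(\xb'(t))\le C(\eps+D(t))$. Hence Proposition \ref{prop:key} becomes
\begin{equation}\label{eq:closed}
\P(\sigma_1\le t)+\E\int_0^{t\wedge\sigma_1}Z_1\,\dd s\le Cq\eps+C\int_0^tD(s)\,\dd s.
\end{equation}

Next we estimate the error in the force,
\[
e_i(t)=\Big|\frac1N\sum_{j\ne i}\nabla G(x_{ij}(t))-\nabla G*\rho_t(\bar x_i(t))\Big|.
\]
Let $\bar e_i$ and $\bar Z_i$ be defined as $e_i$ and $Z_i$, with every $x_j$ replaced by $\bar x_j$. By Lemma \ref{lem:iid}(a), $\E\bar e_i+\E\bar Z_i\le C\eps$. By Lemma \ref{lem:pointwise},
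\[
e_i\le\bar e_i+\frac CN\sum_{j\ne i}\Big(\delta_i+\delta_j+\phi(x_{ij},\delta_i+\delta_j)+\phi(\bar x_{ij},\delta_i+\delta_j)\Big).
\]
Sum over $\mathcal I=\{i:t<\sigma_i\}$ and apply Lemma \ref{lem:counting} to both configurations. By exchangeability,
\[
\E\big[\one\{t<\sigma_1\}e_1(t)\big]\le C\Big(\eps+\E\,\varpi(\delta_1(t))+\E\big[\one\{t<\sigma_1\}Z_1(t)\big]\Big).
\]
The concave function $\varpi$ lies below its tangent at $\eps$, that is, $\varpi(\delta)\le\eps+q\delta$. With \eqref{eq:closed} this gives
\begin{equation}\label{eq:force}
\E\int_0^{t\wedge\sigma_1}e_1\,\dd s\le Cq\eps+Cq\int_0^tD(s)\,\dd s.
\end{equation}

Now subtract the equations \eqref{eq:integrated} for $v_1$ and $\bar v_1$. The difference between the baths contributes at most
\[
\|\Lambda-\bar\Lambda\|_{L^1(0,T)}\,\E\|\bar v_1\|_T+\E\|B_1-\bar B_1\|_T\le C\eps.
\]
Since $\nabla U$ is Lipschitz and $\|\Lambda\|_T\le\Gamma$, estimates \eqref{eq:closed} and \eqref{eq:force} yield
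\[
V(t)\le Cq\eps+C\int_0^t(V+qD)\,\dd s,\qquad D(t)\le Cq\eps+C\int_0^t(V+D)\,\dd s.
\]
The function $y=V+\sqrt q\,D$ therefore satisfies $y(t)\le Cq^{3/2}\eps+C\sqrt q\int_0^ty\,\dd s$. By Gronwall's inequality,
\[
\Delta_N(T)\le D(T)+V(T)\le Cq^{3/2}\eps\,e^{C\sqrt q}.
\]
This is \eqref{eq:main}, after enlarging $C$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
We take $R=1/\alpha$. The left side of \eqref{eq:eps} is then
\[
\frac N{\alpha^2}+\frac{2\alpha^2}{\lambda^2N}+N^{-1/3}.
\]

(a) Fix a large $\lambda$. The right side of \eqref{eq:mode} is at most $\lambda^2\min(|\omega|^{-1},\alpha^{-1})$. So the bath contains the mode $(\lambda,\alpha)$ for all large $\alpha$. With $\alpha=\sqrt{\lambda N}$, condition \eqref{eq:eps} holds with $\eps=4/\lambda$ for large $N$. Let $N\to\infty$ and then $\lambda\to\infty$ in \eqref{eq:main}.

(b) The spectral density of $c|t|^{-\theta}$ is a positive multiple of $|\omega|^{\theta-1}$. Since $\alpha^{1+\theta}|\omega|^{1-\theta}\le\alpha^2+\omega^2$, there is $c'>0$ such that the bath contains the mode $(\lambda,\alpha)$ with $\lambda^2=c'\alpha^\theta$ for every $\alpha\ge1$. The choice $\alpha=N^{2/(4-\theta)}$ gives $\eps=CN^{-\theta/(4-\theta)}$.

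(c) The spectral density of $2\gamma\delta_0$ is $\gamma/\pi$, so the argument in (b) applies with $\theta=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:white}]
The bath is a single mode with $\lambda^2=\bar\gamma\alpha$. With $R=\max(N^{-2/3},(N\alpha)^{-2/5})$, the first two terms of \eqref{eq:eps} are at most $C(N^{-1/3}+(N/\alpha^4)^{1/5})$. Also $\|\Lambda-\bar\Lambda\|_{L^1(0,T)}\le\bar\gamma/\alpha$. Write $B=\lambda\int_0^\cdot z\,\dd s$, where $z$ is stationary and $\dd z=-\alpha z\,\dd t+\sqrt{2\alpha}\,\dd W$, and take $\bar B=\sqr{}\!\sqrt{2\bar\gamma}\,W$. Then
\[
B(t)-\bar B(t)=\sqrt{\bar\gamma/\alpha}\,\big(z(0)-z(t)\big).
\]
Splitting $[0,T]$ into intervals of length $1/\alpha$ and using Gaussian tails gives $\E\|z\|_T\le C\sqrt{\log\alpha}$ for $\alpha\ge2$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{remark}\label{rem:open}
For a fixed mode $(\lambda,\alpha)$, the cost in \eqref{eq:eps} is small only when $R\gg N^{-1/3}$, and then $NR^2$ is large. So the mean-field limit for $\gamma=0$ and a fixed finite sum of exponentials remains open, as does the problem without any bath. We also do not know whether $T^*=\infty$ for large data when $K\ne0$.
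\end{remark}

\appendix

\section{Auxiliary estimates on singular sums}\label{sec:appendix}

We use the notation $\D,\kappa,C_0,n_\ell,Z,Z_i,\Z$ of Section \ref{sec:removal}, and set
\[
\phi(p,\delta)=\sum_{\ell\in\D}\ell^{-3}(\ell\wedge\delta)\,\one\{|p|\le\ell\},\qquad\varpi(\delta)=\delta\log(e/\delta).
\]
The function $\phi$ is subadditive in $\delta$, and for $\delta\in[0,1]$,
\begin{equation}\label{eq:phi}
\int_{\R^3}\phi(p,\delta)\,\dd p=\kappa\sum_{\ell\in\D}\ell\wedge\delta\le C\varpi(\delta).
\end{equation}

\begin{lemma}\label{lem:pointwise}
If $p,p'\ne0$ and $\delta\ge1\wedge|p-p'|$, then
\[
|\nabla G(p)-\nabla G(p')|\le C\big(\delta+\phi(p,\delta)+\phi(p',\delta)\big).
\]
\end{lemma}

\begin{proof}
Suppose that $|p|\le|p'|$. The left side is at most $C|p|^{-3}(|p|\wedge|p-p'|)$. This follows from the mean value theorem if $|p-p'|\le|p|/2$, and from the triangle inequality otherwise. If $|p|>1$, the bound is at most $C\delta$. If $\ell/2<|p|\le\ell$ with $\ell\in\D$, it is at most $C\ell^{-3}(\ell\wedge\delta)$.
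\end{proof}

In the next lemma, crowding is evaluated only at the particles in $\mathcal I$, although $j$ runs over all particles.

\begin{lemma}\label{lem:counting}
Let $x_1,\dots,x_N$ be distinct, let $\delta_1,\dots,\delta_N\in[0,1]$, and let $\mathcal I\subset\{1,\dots,N\}$. Then
\[
\frac1{N}\sum_{i\in\mathcal I}\sum_{j\ne i}\phi(x_{ij},\delta_i+\delta_j)\le C\sum_{i=1}^N\varpi(\delta_i)+4\sum_{i\in\mathcal I}Z_i.
\]
\end{lemma}

\begin{proof}
Write $n^i_\ell=n_\ell(x_i;(x_j)_{j\ne i})$, and fix $\ell\in\D$. If $n^i_{2\ell}>C_0(2\ell)^3$, then $2\ell\in\D$, because $n^i_{2\ell}<1\le C_0$. The terms with this $i$ and $\ell$ add up to at most $\ell^{-2}n^i_\ell\le4(2\ell)^{-2}n^i_{2\ell}$. Summing over such $\ell$ gives at most $4Z_i$.

Each remaining pair $(i,j)$ with $|x_{ij}|\le\ell$ satisfies $n^i_\ell\vee n^j_\ell\le n^i_{2\ell}\le8C_0\ell^3$. So an index occurs at most $8C_0N\ell^3$ times in either position among these pairs. They contribute at most $16C_0\sum_i\ell\wedge\delta_i$. Sum over $\ell$ and use \eqref{eq:phi}.
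\end{proof}

\begin{lemma}\label{lem:iid}
Let $\bar x_1,\dots,\bar x_N$ be i.i.d.\ with density $\rho\le\rho_*$.

\textup{(a)} We have
\[
\E\,Z\big(\bar x_1;(\bar x_j)_{j\ge2}\big)+\E\Big|\frac1N\sum_{j\ge2}\nabla G(\bar x_{1j})-\nabla G*\rho(\bar x_1)\Big|\le CN^{-1/3}.
\]

\textup{(b)} For arbitrary random points $\xb'=(x_2,\dots,x_N)$ and $\delta_j=1\wedge|x_j-\bar x_j|$,
\[
\E\,\Z(\xb')\le CN^{-1/3}+\frac CN\sum_{j\ge2}\E\delta_j.
\]
\end{lemma}

\begin{proof}
For $\ell>0$, let $\bar n_\ell(x)=n_\ell(x;(\bar x_j)_{j\ge2})$ and $m_\ell(x)=\E\bar n_\ell(x)$. Then $m_\ell\le\kappa\rho_*\ell^3$ and $\int m_\ell\,\dd x\le\kappa\ell^3$, and the variance of $\bar n_\ell$ is at most $m_\ell/N$. If $\bar n_\ell>2\kappa\rho_*\ell^3$, then $\bar n_\ell\le2(\bar n_\ell-m_\ell)\le2\ell^{-3}(\bar n_\ell-m_\ell)^2$. Hence
\begin{equation}\label{eq:chebyshev}
\E\big[\bar n_\ell(x)\one\{\bar n_\ell(x)>2\kappa\rho_*\ell^3\}\big]\le m_\ell(x)\Big(1\wedge\frac2{N\ell^3}\Big).
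\end{equation}
Note also that $\sum_{\ell\in\D}\ell\,(1\wedge(N\ell^3)^{-1})\le CN^{-1/3}$.

(a) The bound on the first term follows from \eqref{eq:chebyshev} by conditioning on $\bar x_1$. For the second term, split $\nabla G$ at the radius $r=N^{-1/3}$. The inner part contributes at most $Cr$. By a variance computation, the outer part contributes at most $C(Nr)^{-1/2}+C/N$.

(b) For $\ell\in\D$, let $n'_\ell(x)=N^{-1}\#\{j\ge2:|x-x_j|\le\ell,\ \delta_j\ge\ell\}$. Then $n_\ell(x;\xb')\le n'_\ell(x)+\bar n_{2\ell}(x)$. Since $C_0\ell^3/2=2\kappa\rho_*(2\ell)^3$,
\[
n_\ell\,\one\{n_\ell>C_0\ell^3\}\le2n'_\ell+2\bar n_{2\ell}\,\one\{\bar n_{2\ell}>2\kappa\rho_*(2\ell)^3\}.
\]
Multiply by $\ell^{-2}$, integrate in $x$, take expectations and sum over $\ell\in\D$. By \eqref{eq:chebyshev}, the last term contributes at most $CN^{-1/3}$. The first contributes
\[
\frac{2\kappa}N\sum_{j\ge2}\E\sum_{\ell\in\D}\ell\,\one\{\ell\le\delta_j\}\le\frac{4\kappa}N\sum_{j\ge2}\E\delta_j.\qedhere
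\]
\end{proof}

\end{document}
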